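# Birkhoff's theorem for balls in hyperbolic and acylindrically hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the pointwise ergodic theorem for uniform averages over spheres and balls in every finitely generated acylindrically hyperbolic group. It holds for every finite symmetric generating set, every probability-preserving action and every function in $L\log L$. The only obstructions to convergence to the space average are a finite period and a finite quotient, both independent of the action. For hyperbolic groups this settles Bufetov's 2002 conjecture, after a necessary correction. The theorem also covers mapping class groups and $\mathrm{Out}(F_n)$. The same proof gives the ergodic theorem for Riemannian balls in variable negative curvature, and for large leafwise balls in foliated bundles with a transverse invariant measure.

## 1. Introduction

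Alvarez [Al] studies large balls in the leaves of a foliated bundle over a closed negatively curved manifold, viewing them as multidimensional Birkhoff averages. He proves that they equidistribute when the holonomy acts projectively on $\mathbb{CP}^1$ and preserves no probability measure. Birkhoff's own theorem concerns the opposite situation: an arbitrary action that does preserve a probability measure. We treat that situation, for a much larger class of groups.

For a probability-measure-preserving (p.m.p.) action of $\Gamma$ on $(\Omega,m)$, put $\pi(g)f(\omega)=f(g^{-1}\omega)$ and $\pi(\mu)=\sum_g\mu(g)\pi(g)$. For a subgroup $H$, let $\mathbb E[f|H]$ be the conditional expectation on the $H$-invariant sets. Given a word metric, let $\sigma_n$ and $\beta_n$ be the uniform probability measures on the sphere $S_n$ and the ball $B_n$.

### Previous results

For free groups with free generators, $\pi(\sigma_{2n})f$ converges almost everywhere when $f\in L^q$, $q>1$ (Nevo–Stein [NS]), and when $f\in L\log L$ (Bufetov [Bu]). This fails in $L^1$ (Tao [Ta]). Bufetov's method applies to groups with a symmetric Markov coding, and he conjectured the $L^q$ theorem for all hyperbolic groups and all generating sets [Bu, Conjecture 1]. Bufetov, Klimenko and Series [BKS] proved it for Fuchsian groups with the side pairings of a suitable fundamental domain.

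For general hyperbolic groups the known results are weaker.

- Cesàro means of spherical averages converge (Bufetov–Khristoforov–Klimenko [BKK], Pollicott–Sharp [PS], Bowen–Nevo [BN]).
- Spheres equidistribute in finite actions, after an additional average over the cosets of a finite-index subgroup (Bowen [Bo]).
- Balls satisfy maximal inequalities [BN].
- For CAT($-1$) and similar metrics, there exist weights on spherical shells that satisfy the pointwise theorem [BN].

For uniform averages over Riemannian balls, the pointwise theorem is known in the locally symmetric case, by representation theory (Gorodnik–Nevo [GN]). For word balls in general acylindrically hyperbolic groups, we know of no earlier mean ergodic theorem or ergodic maximal inequality.

### New results

A group is *acylindrically hyperbolic* if it has a non-elementary acylindrical action on a hyperbolic space [Os]. Examples include non-elementary hyperbolic and relatively hyperbolic groups, mapping class groups of closed surfaces of positive genus, and $\mathrm{Out}(F_n)$ for $n\ge2$.

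**Theorem A.** *Let $\Gamma$ be a finitely generated acylindrically hyperbolic group, with any finite symmetric generating set. There are an integer $p\ge1$, a finite-index normal subgroup $\Gamma_0$, and probability measures $\rho_0,\dots,\rho_{p-1}$ on $\Gamma/\Gamma_0$ with the following property. For every p.m.p. action, every $f\in L\log L$ and every $0\le r<p$,*
$$\pi(\sigma_{pn+r})f\ \longrightarrow\ \sum_{g\Gamma_0\in\Gamma/\Gamma_0}\rho_r(g\Gamma_0)\,\pi(g)\,\mathbb E[f|\Gamma_0]$$
*almost everywhere and in $L^1$. Convergence holds in $L^q$ if $f\in L^q$, $1<q<\infty$. The same is true for balls, with other measures $\rho_r$.*

*In particular, if the action is weakly mixing, or if every finite-index subgroup acts ergodically, then $\pi(\sigma_n)f$ and $\pi(\beta_n)f$ converge almost everywhere to $\int f\,dm$.*

*Moreover, $|S_{pn+r}|\sim c_re^{\delta(pn+r)}$ for some constants $c_r,\delta>0$.*

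Bufetov's conjecture predicts period $2$ and a limit invariant under all elements of even length. Elementary examples show that both predictions must be relaxed as in Theorem A.

- In $\langle a,b\mid a^2,b^3\rangle$ with generators $a,b^{\pm1}$, the character $a\mapsto-1$, $b\mapsto1$ equals $(-1)^n$ on $S_{2n}$.
- In $F_2\times\mathbb Z/3$ with the standard generators, the image of $\sigma_n$ in $\mathbb Z/3$ is $(\frac35,\frac15,\frac15)$ for all $n\ge2$.

By [Ta], $L\log L$ cannot be replaced by $L^1$.

Now let $\Gamma$ act properly and cocompactly by isometries on a proper geodesic space $(Y,d)$ with base point $o$. Put $|g|=d(o,go)$ and $B_t=\{g:|g|\le t\}$. Let $\beta_t$ be the uniform probability measure on $B_t$.

**Theorem B.** *Let $\Gamma\backslash Y$ be a closed Riemannian manifold of dimension at least two and negative sectional curvature, with universal cover $Y$. Let $\Gamma$ act on $(\Omega,m)$ by a p.m.p. action.*

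1. *For $f\in L\log L(\Omega)$, we have $\pi(\beta_t)f\to\mathbb E[f|\Gamma]$ almost everywhere and in $L^1$.*
2. *Suppose the action is ergodic, and let $f$ be of class $L\log L$ on the foliated bundle $\Gamma\backslash(Y\times\Omega)$. For every $x\in Y$ and almost every $\omega$,*
$$\frac1{\operatorname{vol}B(x,t)}\int_{B(x,t)}f(y,\omega)\,dy\ \longrightarrow\ \int f\,dm_0 .$$
*Here $m_0$ is the probability measure proportional to $h_0(y)\,dy\,dm$, and $h_0(y)$ is the mass of the Patterson–Sullivan measure at $y$.*

The measure $m_0$ is Alvarez's $F$-harmonic measure associated with $m$, for the potential $F=0$.

**Theorem C.** *Let $\Gamma$ be acylindrically hyperbolic and act properly and cocompactly by isometries on a proper geodesic space. Then $|B_t|\asymp e^{\delta t}$ for some $\delta>0$. In every p.m.p. action, the maximal function $\mathcal Mf=\sup_{t\ge0}\pi(\beta_t)|f|$ satisfies*
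$$\|\mathcal Mf\|_q\le C_q\|f\|_q\quad(q>1),\qquad \|\mathcal Mf\|_1\le C\Big(1+\int|f|\log^+|f|\,dm\Big).$$

The growth estimate is due to Coornaert [Co] for hyperbolic groups, and to Yang [Ya] when there is a strongly contracting element. Ding and Yang [DY1] ask whether it holds for all word metrics on mapping class groups. Our proof of this estimate is a variant of the "forbidden elements" count of Fujiwara and Sela [FS].

### Method

We use no symbolic coding, and we do not assume that geodesics of $Y$ fellow travel. The central step (§5) shows that all geodesics to a typical group element pass through a bounded bottleneck at a prescribed time. Consequently, an average of radius $s+t$ is, up to a small error, a sum of boundedly many products of averages of radii $s$ and $t$.

This decomposition does two jobs. It makes the averages asymptotically almost periodic in finite-dimensional representations, and it turns mean convergence into pointwise convergence. The possible frequencies and representations are then determined on the horofunction boundary (§§6–7).

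Several ideas come from earlier work. The maximal inequality is a finite version of the martingale and horospherical arguments of [Bu, BN]. The passage from mean to pointwise convergence follows [Bu], with our decomposition replacing powers of a Markov operator. Lemma 6.3 is double ergodicity with coefficients, as in Kaimanovich [Ka] and Bader–Furman [BF]. The use of cross ratios follows Babillot [Bab]. Linear progress of typical elements, part of Proposition 4.1, is closely related to results of Ding and Yang [DY2].

## 2. Tree geometry

Until Lemma 6.2 we work in the setting of Theorem C. The letters $c,C$ denote positive constants that may change from line to line.

Fix $D\ge1$ such that every point of $Y$ lies within $D$ of $\Gamma o$. Cutting a geodesic gives, for $s,t,a\ge0$,
$$B_{s+t}\subset B_{s+D}B_{t+D},\qquad\text{and hence}\qquad |B_{t+a}|\le C_a|B_t|. \tag{2.1}$$

We quote three facts.

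- **[Bal]** The group $\Gamma$ has a possibly infinite generating set whose Cayley graph $X$ is a quasi-tree, and on which its action is non-elementary and acylindrical. Acylindrical means that for each $r$ there are $L_0,N_0$ such that, given two points at distance at least $L_0$, at most $N_0$ elements move both by at most $r$.
- **[Ke]** A quasi-tree $X$ admits a map $\tau$ to a simplicial tree $T$ that changes distances by at most an additive constant $\kappa\ge1$.
- **[Os, Theorem 1.1]** A non-elementary acylindrical action on a hyperbolic space has infinitely many independent loxodromic elements.

Put $\|g\|=d_X(e,g)$. By the Švarc–Milnor lemma, $\|g\|\le A(|g|+1)$ for some $A$. Write $(x|y)_a$ for the Gromov product in $X$, and $(x|y)=(x|y)_e$. Define the *overlap*
$$\begin{aligned}\operatorname{ov}(a,b;x,y)&=\tfrac12\big(d_X(a,y)+d_X(b,x)-d_X(a,x)-d_X(b,y)\big)\\&=d_X(a,b)-(x|b)_a-(a|y)_b .\end{aligned}\tag{2.2}$$

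These quantities are $\Gamma$-invariant and differ by at most $2\kappa$ from their counterparts in $T$. In a tree, $(x|y)_a$ is the distance from $a$ to $[x,y]$. The overlap is the length of $[a,b]\cap[x,y]$, counted positively when the orientations agree and negatively otherwise.

When arguing "in $T$" we omit $\tau$ from the notation. We never assume that $\tau$ is equivariant. The symbol $O(\kappa)$ denotes a quantity bounded by an absolute multiple of $\kappa$.

**Lemma 2.1.** *There is $L\ge10\kappa$ such that the sets*
$$\mathcal Z(w,v)=\{z\in\Gamma:\operatorname{ov}(z,zw;e,v)\ge L\}$$
*are finite. For each $j$, at most $C(\|w\|+1)^2$ elements of $\mathcal Z(w,v)$ have $\|z\|=j$.*

*Proof.* Fix geodesics in $X$ from $e$ to $w$ and from $e$ to $v$. Under $\tau$, any geodesic of $X$ follows the corresponding segment of $T$ with error $O(\kappa)$. Hence there is $r_0=O(\kappa)$ with the following property. If $L\ge L_0+O(\kappa)$ and $z\in\mathcal Z(w,v)$, there are vertices $a,a'$ on the first geodesic and $b,b'$ on the second such that
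$$d_X(za,b)\le r_0,\qquad d_X(za',b')\le r_0,$$
where $a'$ and $b'$ lie $L_0$ steps after $a$ and $b$.

Take $L_0,N_0$ from acylindricity with $r=2r_0$. Each pair $(a,b)$ then accounts for at most $N_0$ elements $z$. This proves finiteness. If $\|z\|=j$, then $\|b\|$ is within $\|w\|+r_0$ of $j$, which gives the bound. ∎

**Lemma 2.2.** *There is $K_0$ such that, for every $\ell$, there is a set $W(\ell)$ of four elements $w$ with $\|w\|\ge\ell$ and the following property. For each $x\in\Gamma$, at most one $w\in W(\ell)$ has $(x|w)>K_0$, and at most one has $(x|w^{-1})>K_0$.*

*Proof.* Take the $n$-th powers of four independent loxodromic elements $g_i$, with $n$ large. For $i\ne j$, the products $(g_i^n|g_j^n)$ and $(g_i^{-n}|g_j^{-n})$ are bounded independently of $n$. Now use $(w|w')\ge\min\{(x|w),(x|w')\}-O(\kappa)$. ∎

Fix $W=W(L+2K_0)$. Say that $w\in W$ *connects* $a$ to $v$ if $(a^{-1}|w)\le K_0$ and $(w^{-1}|v)\le K_0$. Given $a,u,v$, some $w\in W$ connects $a$ to both $u$ and $v$. If $w$ connects $a$ to $v$, then (2.2) gives
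$$a\in\mathcal Z(w,awv). \tag{2.3}$$
In that case, in $T$, the point $a$ lies within $K_1=K_0+2\kappa$ of $[e,awv]$.

Root $T$ at $e$. For $x\in T$, let $T_x=\{y:x\in[e,y]\}$. Any two such subtrees are nested or disjoint. For $a\in\Gamma$, put $T(a)=T_x$, where $x\in[e,a]$ is at distance $K_1$ from $a$; take $x=e$ if the segment is shorter. Thus
$$w\text{ connects }a\text{ to }v\quad\Longrightarrow\quad awv\in T(a). \tag{2.4}$$

## 3. Packing and the maximal inequality

**Lemma 3.1.** *There are a finite set $W_0\subset\Gamma$ and $c>0$ with the following property. For every finite $E\subset\Gamma$ there is $E'\subset EW_0$ with $|E'|\ge c|E|$ such that the subtrees $T(a)$, $a\in E'$, are pairwise disjoint.*

*Proof.* Let $W_2=W(\ell)$, where $\ell=K_1+3K_0+O(\kappa)$. For each $a$, choose distinct $w,w'\in W_2$ with $(a^{-1}|w),(a^{-1}|w')\le K_0$. Then
$$(aw|aw')\le\|a\|+K_0,\qquad \|aw\|,\|aw'\|\ge\|a\|+\ell-2K_0 .$$
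So $T(aw)$ and $T(aw')$ are disjoint. Call them the *twins* of $a$. Their roots lie within a fixed distance $r$ of $a$.

Suppose first that distinct elements of $E$ are more than $4r$ apart in $T$. Consider the $2|E|$ twins, ordered by inclusion. Roots belonging to different elements are more than $2r$ apart, while the two roots belonging to one element are at most $2r$ apart. So a member that strictly contains another member also contains its twin. In the inclusion forest, every non-minimal member therefore has at least two children. Hence at least $|E|$ members are minimal, and these are pairwise disjoint.

For general $E$, let $W_1=W(L+K_0+4r+O(\kappa))$. Choose $w\in W_1$ such that $(a^{-1}|w)\le K_0$ for at least half of the elements $a\in E$, and keep only those elements. In $T$, the segment $[a,aw]$ contains the final part of $[e,aw]$ of length $\|w\|-K_0-O(\kappa)$. If $aw$ and $a'w$ are within $4r$ in $T$, it follows that $\operatorname{ov}(a',a'w;a,aw)\ge L$. Thus $a^{-1}a'$ lies in the finite set $\mathcal Z(w,w)$.

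A greedy choice now gives at least $c|E|$ elements of $Ew$ that are pairwise more than $4r$ apart. Apply the first case to them, and take $W_0=W_1W_2$. ∎

**Proof of Theorem C.** Apply Lemma 3.1 to $B_s$. By (2.4), each of the resulting subtrees contains at least $|B_t|/4$ elements of $B_{s+t+C}$. Together with (2.1), this gives
$$c|B_s||B_t|\le|B_{s+t}|\le C|B_s||B_t|.$$
Fekete's lemma, applied in both directions, gives $|B_t|\asymp e^{\delta t}$. Since $\Gamma$ is infinite, $\delta>0$.

Fix an integer $N$. Let $\Lambda=B_{N+C}$, where $C$ is chosen so that $B_{N-n}W_0WB_n\subset\Lambda$ for all integers $D\le n\le N$. Put $Q_a=\{g\in\Lambda:g\in T(a)\}$.

For each such $n$, Lemma 3.1 applied to $B_{N-n}$ gives at least $ce^{\delta(N-n)}$ disjoint sets $Q_a$. At least half of them have $|Q_a|\le Ce^{\delta n}$. Call this subfamily $\mathcal Q_n$. Any two elements of $B_n$ have a common connector from $a$, so
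$$Q^{-1}Q\supset B_nB_n\supset B_{2n-2D}\qquad(Q\in\mathcal Q_n). \tag{3.1}$$

For $\phi\ge0$ on $\Lambda$, let $M\phi(g)$ be the largest average of $\phi$ over a member of $\bigcup_n\mathcal Q_n$ containing $g$, or $0$ if there is none. These sets are nested or disjoint, so $M$ is dominated by a martingale maximal operator. It therefore satisfies Doob's $L^q$ and $L\log L$ inequalities for normalized counting measure on $\Lambda$.

Given $f\ge0$ on $\Omega$, put
$$\phi_\omega(g)=f(g^{-1}\omega),\qquad H(\omega)=\frac1{|\Lambda|}\sum_{g\in\Lambda}M\phi_{g\omega}(g).$$
By Jensen's inequality and the invariance of $m$,
$$\int H^q\,dm\le\int\frac1{|\Lambda|}\sum_{g\in\Lambda}\big(M\phi_\omega(g)\big)^q\,dm\le C_q\int f^q\,dm.$$
In the same way, $\int H\,dm\le C(1+\int f\log^+f\,dm)$. On the other hand, (3.1) gives, for every $D\le n\le N$,
$$H(\omega)\ge\frac1{|\Lambda|}\sum_{Q\in\mathcal Q_n}\frac1{|Q|}\sum_{g,g'\in Q}f(g'^{-1}g\omega)\ge ce^{-2\delta n}\sum_{g\in B_{2n-2D}}f(g\omega).$$
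Hence $\sup_{t\le2N-2D}\pi(\beta_t)f\le CH$, with $C$ independent of $N$. Let $N\to\infty$. ∎

## 4. Typical elements of a ball

**Proposition 4.1.** *There are $\alpha,C>0$ such that, for all $x\in\Gamma$, $j\ge0$ and $t\ge r\ge0$:*

(a) $\ \beta_t\{v:(x|v)\ge j\}\le Ce^{-\alpha j}$;

(b) $\ \beta_t\{v:(u|v)<\alpha r\text{ for all }u\in B_r\}\le Ce^{-\alpha r}$.

*In particular, $\beta_t\{v:\|v\|<\alpha t\}\le Ce^{-\alpha t}$.*

*Proof.* **Step 1: for fixed $j$, $\beta_t\{a:\|a\|\le j\}\to0$ as $t\to\infty$.**

For $a\in B_t$ with $\|a\|\le j$ and $v\in B_{t-|a|}$, choose $w$ connecting $a$ to $v$. Then $awv\in B_{t+C}$. By (2.3) and Lemma 2.1, the map $(a,v)\mapsto awv$ is at most $C_j$-to-one. Counting and letting $t\to\infty$ gives
$$\sum_{\|a\|\le j}e^{-\delta|a|}<\infty.$$
The claim follows by dominated convergence.

**Step 2: $\beta_t\{v:(x|v)\ge j\}\le C/j$, uniformly in $x$ and $t$.**

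Let $E\subset B_t$ be this set, and suppose that $\varepsilon=\beta_t(E)>0$ and that $j$ is large. Then $j\le A(t+1)$. Fix $C_0\ge D$ with $W_0W\subset B_{C_0}$. Put $N=\lfloor cj\rfloor$, with $c$ so small that $N\le t$ and $\|g\|\le j/10$ on $B_{N+C_0}$.

For $n\le N$, use (2.1) to write each $v\in E$ as $v'v''$ with $v'\in B_{t-n+D}$ and $v''\in B_{n+D}$. The set $E_n$ of the elements $v'$ satisfies $|E_n|\ge c\varepsilon e^{\delta(t-n)}$. For $g\in B_{N+C_0}$ and $v'\in E_n$, we have $(gx|gv')\ge8j/10$.

Let $\iota(g)$ be the point of $[e,gx]\subset T$ at distance $j/2$ from the root. Then $gE_n\subset T_{\iota(g)}$. So $gE_n$ and $g'E_{n'}$ are disjoint whenever $\iota(g)\ne\iota(g')$.

Apply Lemma 3.1 to $B_n$. If $a$ is one of the resulting elements and $w$ connects $a$ to $x$, then $\iota(aw)\in T(a)$ by (2.4). Hence $\iota$ takes at least $c_1e^{\delta n}$ values on $B_{n+C_0}$.

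Let $n\le N$ run over the positive multiples of a large fixed integer $n_0$. Inductively choose sets $G_n\subset B_{n+C_0}$ of size $\lfloor c_1e^{\delta n}/2\rfloor$ so that all chosen elements have distinct images under $\iota$. This is possible because the earlier sets contain at most $c_1e^{\delta n}/2$ elements in total. Then
$$|B_{t+C_0+D}|\ge\sum_n|G_n||E_n|\ge c\lfloor N/n_0\rfloor\,\varepsilon e^{\delta t}.$$
So $\varepsilon\le C/j$.

**Step 3: exponential bounds.**

Fix a small $\varepsilon>0$. By Step 2, choose $K$ with $\beta_t\{v:(x|v)>K\}\le\varepsilon$ for all $x,t$. By Step 1, choose $k>2D$ with $\beta_{k+2D}\{w:\|w\|<2K+L\}\le\varepsilon$.

For $n\ge1$ with $nk\le t$, sample $(w_1,\dots,w_n,v')$ uniformly from
$$\Pi=(B_{k+2D})^n\times B_{t-nk+D}.$$
Put $u_0=e$, $u_i=w_1\cdots w_i$ and $v=u_nv'$. We have $|\Pi|\le C_1^n|B_t|$, where $C_1$ does not depend on $k$ or $\varepsilon$. Call an index $i$ *good* if both of the following hold:

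1. $\|w_i\|\ge2K+L$, and $(u_{i-1}^{-1}y|w_i)\le K$ for $y=e$ and $y=x$;
2. $(w_i^{-1}|w_{i+1}\cdots w_nv')\le K$.

Given the earlier coordinates, the first condition fails with probability at most $3\varepsilon$. Given the later coordinates, the second fails with probability at most $\varepsilon$. If fewer than $n/2$ indices are good, one of the two conditions fails at least $n/4$ times. This has probability at most $2\cdot2^n(3\varepsilon)^{n/4}$. Choose $\varepsilon$ so that this is at most $2(eC_1)^{-n}$.

Every $v\in B_t$ arises from a point of $\Pi$, as follows. For $i\ge1$, take $u_io$ within $D$ of the point at time $ik$ on a geodesic from $o$ to $vo$, and take $u_i=v$ once $ik\ge|v|$. Outside a set of $\beta_t$-measure at most $2e^{-n}$, this decomposition has at least $n/2$ good indices. The corresponding elements $u_{i-1}$ are distinct, since $w_i\ne e$ and $k>2D$. By (2.2), each good index satisfies
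$$\operatorname{ov}(u_{i-1},u_i;y,v)\ge L\qquad(y=e,\,x).$$

Take $y=x$. In $T$, the segment $[x,v]$ meets $[u_{i-1},u_i]$, so $(x|v)\le Cn$. Choosing $n=\lfloor cj\rfloor$ with $c$ small proves (a). The condition $nk\le t$ holds for large $j$, because the set in (a) is empty unless $j\le A(t+1)$.

Take $y=e$. Then $u_{i-1}\in\mathcal Z(w_i,v)$. By Lemma 2.1, at most $C(\ell+1)$ good indices have $\|u_{i-1}\|\le\ell$. So some good index satisfies
$$(u_{i-1}|v)\ge\|u_{i-1}\|-\|w_i\|-O(\kappa)\ge cn-C.$$
With $n=\lfloor r/k\rfloor$ we have $u_{i-1}\in B_r$. This proves (b), since bounded values of $r$ are absorbed in the constant. The last assertion follows from $(u|v)\le\|v\|$. ∎

## 5. Bottlenecks and a finite-rank decomposition

Given $s,t\ge0$, a *factorization* of $g$ is a pair $(u,v)\in B_s\times B_t$ with $uv=g$. Let $\mathrm{Bad}_R(s,t)$ be the set of $g$ having two factorizations $(u,v)$ and $(u',v')$ with $|u^{-1}u'|>R$.

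**Proposition 5.1.** *For every $\varepsilon>0$ there are $C_\varepsilon$ and $R$ such that, for all $s,t\ge0$:*

(a) $\ \beta_s*\beta_t\le C_\varepsilon\beta_{s+t}+\lambda$ *for some positive measure $\lambda$ of mass at most $\varepsilon$;*

(b) $\ (\beta_s*\beta_t)(\mathrm{Bad}_R(s,t))\le\varepsilon$.

*Proof.* Fix a large $r$. Call $(u,v)$ *regular* if $(u^{-1}|v)\le\alpha r/2$ and $(w|v)\ge\alpha r$ for some $w\in B_r$. By Proposition 4.1, when $t\ge r$ the proportion of irregular pairs in $B_s\times B_t$ is at most $Ce^{-cr}$.

Let $(u,v)$ and $(u',v')$ be regular factorizations of $g$. In $T$, both $u$ and $u'$ lie within $\alpha r/2+O(\kappa)$ of $[e,g]$. Label them so that the projection of $u$ to $[e,g]$ is no farther from $e$ than that of $u'$. Put $z=u^{-1}u'$, and choose $w'\in B_r$ with $(w'|v')\ge\alpha r$.

The segment $[u',u'w']$ follows $[u',g]$ for length at least $\alpha r-O(\kappa)$. After its first $\alpha r/2+O(\kappa)$ units, $[u',g]$ is contained in $[u,g]$. For large $r$ this gives
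$$\operatorname{ov}(z,zw';e,v)=\operatorname{ov}(u',u'w';u,g)\ge L+4\kappa. \tag{5.1}$$
The projection of $u$ lies on $[e,u']$, so we also have
$$(z^{-1}|u'^{-1})=(u|e)_{u'}=\|z\|-(e|u')_u\ge\|z\|-\alpha r. \tag{5.2}$$

The two factorizations are determined by $(v,z,u')$. Given $v$ and $j=\|z\|$, Lemma 2.1 and (5.1) leave at most $C_r$ choices of $z$. Given $z$, Proposition 4.1(a) and (5.2) leave at most $C_re^{-\alpha j}|B_s|$ choices of $u'$. Summing over $j\ge\ell$, we obtain
$$\#\{\text{pairs of regular factorizations of a common element, with }\|z\|\ge\ell\}\le C_re^{-\alpha\ell}|B_s||B_t|. \tag{5.3}$$

(a) If $t<r$, then $\beta_s*\beta_t\le C_r\beta_{s+t}$. Assume $t\ge r$, and let $n(g)$ be the number of regular factorizations of $g$. Taking $\ell=0$ in (5.3) gives $\sum_gn(g)^2\le C_r|B_s||B_t|$. So the regular pairs with $n(uv)>P$ have proportion at most $C_r/P$. The other regular pairs contribute at most $CP\beta_{s+t}$ to the convolution. Choose first $r$ and then $P$ large.

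(b) By (a), it suffices to make $\beta_{s+t}(\mathrm{Bad}_R(s,t))$ uniformly small. Choose successively $r$, $\ell$ and $r'\ge r$ large. If $t<r'$, then always $|z|=|vv'^{-1}|\le2r'$. Otherwise, discard every $g$ that has one of the following:

- an irregular factorization;
- two regular factorizations with $\|z\|\ge\ell$;
- a factorization $(u,v)$ with $(a|v)<\alpha r'$ for all $a\in B_{r'}$.

The discarded set has $\beta_{s+t}$-measure at most $Ce^{-cr}+C_re^{-\alpha\ell}+Ce^{-\alpha r'}$.

Take two factorizations of a remaining $g$, labelled as above. Choose $a\in B_{r'}$ with $(a|v)\ge\alpha r'$. In $T$, the segment $[z,zw']$ stays within $\ell+A(r+1)+O(\kappa)$ of the root. For large $r'$, the segments $[e,v]$ and $[e,a]$ agree throughout this region. So (5.1) gives $z\in\mathcal Z(w',a)$.

The union of these sets over $w'\in B_r$ and $a\in B_{r'}$ is finite and independent of $s,t$. Choose $R\ge2r'$ so that $B_R$ contains it. ∎

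Let $\mathcal L$ be the space of $1$-Lipschitz functions $b:Y\to\mathbb R$, with the topology of locally uniform convergence. The sets $\{b:|b(o)|\le r\}$ are compact. For $\Phi\in C_c(\mathcal L)$ and $t\ge0$, define a finitely supported function on $\Gamma$ by
$$\mu_t^\Phi(g)=e^{-\delta t}\,\Phi\big(d(\cdot,go)-t\big).$$
If $\Phi$ vanishes when $|b(o)|>r$, then
$$|\mu^\Phi_t|\le C_r\|\Phi\|_\infty\,\beta_{t+r}. \tag{5.4}$$

**Proposition 5.2.** *For every $\Phi\in C_c(\mathcal L)$ and $\varepsilon>0$ there are $\Phi_1,\dots,\Phi_n\in C_c(\mathcal L)$ with the following property. For every $s\ge0$ there is a partition $B_{s+D}=P_1\sqcup\dots\sqcup P_n$ such that, for all $t\ge0$,*
$$\Big\|\mu^\Phi_{s+t}-\sum_{i=1}^ne^{-\delta s}\,\mathbf 1_{P_i}*\mu_t^{\Phi_i}\Big\|_{\ell^1(\Gamma)}\le\varepsilon.$$

*Proof.* By (5.4), we may replace $\Phi$ by a uniform approximation supported in a fixed compact set. By Stone–Weierstrass, we may therefore assume, for some $r$, that $\Phi$ vanishes when $|b(o)|>r$ and that
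$$|\Phi(b)-\Phi(b')|\le C\sup_{d(o,x)\le r}|b(x)-b'(x)|.$$

Choose a Lipschitz function $\chi:\mathbb R\to[0,1]$ that equals $1$ on $[-r-D,r+D]$ and vanishes outside $[-r-D-1,r+D+1]$. Put $K=2r+3D+1$. Take $R$ from Proposition 5.1(b), for a small $\varepsilon'$. For $b\in\mathcal L$, let
$$b^R(x)=\min_{d(o,y)\le R+D}\big(d(x,y)+b(y)\big).$$
For $s\ge0$ and $u\in B_{s+D}$, define
$$\Psi_{s,u}(b)=\Phi\big(b^R\circ u^{-1}-s\big)\cdot\frac{\chi(b(o))}{\max\Big\{1,\ \sum_{z\in B_R,\ uz\in B_{s+D}}\chi(b(zo))\Big\}}.$$
We compare $\mu^\Phi_{s+t}$ with
$$\tilde\mu(g)=e^{-\delta(s+t)}\sum_{uv=g,\ u\in B_{s+D}}\Psi_{s,u}\big(d(\cdot,vo)-t\big).$$

Put $\Sigma(g)=\sum_{uv=g,\,u\in B_{s+D}}\chi(|v|-t)$. If $\mu^\Phi_{s+t}(g)\ne0$, then cutting a geodesic from $o$ to $go$ at time $\min(s,|g|)$ shows that $\Sigma(g)\ge1$.

Suppose that $g\notin\mathrm{Bad}_R(s+K,t+K)$. Let $(u,v)$ contribute a nonzero term to $\Sigma(g)$, and put $b=d(\cdot,vo)-t$. Since $b(zo)=|z^{-1}v|-t$, the sum in the denominator of $\Psi_{s,u}(b)$ equals $\Sigma(g)$.

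Next let $d(o,x)\le r$. A geodesic from $x$ to $go$ has length at most $s+t+2r+2D+1$. Cut it at time $s$, or at its endpoint if it is shorter. The cut point is within $D$ of some $u'o$, where $u'\in B_{s+K}$ and $u'^{-1}g\in B_{t+K}$. Thus the geodesic passes within $R+D$ of $uo$, and
$$b^R(u^{-1}x)-s=d(x,go)-s-t.$$
It follows that
$$\tilde\mu(g)=\mu^\Phi_{s+t}(g)\,\frac{\Sigma(g)}{\max\{1,\Sigma(g)\}}=\mu^\Phi_{s+t}(g).$$

Both $|\tilde\mu|$ and $|\mu_{s+t}^\Phi|$ are bounded by $C\beta_{s+K}*\beta_{t+K}$, with $C$ independent of $R$. Hence $\|\tilde\mu-\mu^\Phi_{s+t}\|_1\le C\varepsilon'$.

Finally, the functions $\Psi_{s,u}$ are uniformly bounded and are supported in a common compact set. They are uniformly Lipschitz with respect to $\sup_{d(o,y)\le R+D}|b(y)-b'(y)|$. By Arzelà–Ascoli, this family has a finite $\varepsilon'$-net $\Phi_1,\dots,\Phi_n$ in the supremum norm. Assign $u$ to a part $P_i$ for which $\|\Psi_{s,u}-\Phi_i\|_\infty\le\varepsilon'$. By (5.4), this replacement changes $\tilde\mu$ by at most $C\varepsilon'$ in $\ell^1$. ∎

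## 6. The boundary

Let $\mathcal L_0=\{b\in\mathcal L:b(o)=0\}$, with the action $(gb)(x)=b(g^{-1}x)-b(g^{-1}o)$. Put $b_g=d(\cdot,go)-|g|$. A *horofunction* is a limit of functions $b_g$ with $|g|\to\infty$. From every point of $Y$, a horofunction has a *descending ray*, meaning a geodesic ray along which it decreases at unit speed.

Let $\overline\Gamma$ be the closure of the points $(b_g,(\cdot|g))$ in $\mathcal L_0\times\prod_{u\in\Gamma}[0,\|u\|]$. It is compact and metrizable, and left multiplication extends to a continuous action on it. Write its points as $\xi=(b_\xi,(\cdot|\xi))$.

The identity $(u|uv)=\|u\|-(u^{-1}|v)$ and Proposition 4.1(a) pass to limits. So Proposition 4.1 gives, uniformly in $\xi\in\overline\Gamma$,
$$\beta_t\{u:(u|u\xi)<\alpha t/2\}\le Ce^{-ct}. \tag{6.1}$$

For $0<\eta\le1$, let $\nu_\eta$ give mass $\eta e^{-(\delta+\eta)|g|}$ to each $g$. Then
$$\nu_\eta=\int_0^\infty a_\eta(t)\,\beta_t\,dt,\qquad a_\eta(t)=\eta(\delta+\eta)e^{-(\delta+\eta)t}|B_t|\asymp\eta e^{-\eta t}. \tag{6.2}$$
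Fix a sequence $\eta_k\to0$ along which the images of these measures on $\overline\Gamma$ converge. The limit $\nu$ is finite and nonzero, and $b_\xi$ is a horofunction for $\nu$-almost every $\xi$. Since $|g^{-1}v|=|v|+b_v(go)$, we have
$$g_*\nu=e^{-\delta b_\xi(go)}\,\nu. \tag{6.3}$$

For $b,b'\in\mathcal L_0$, put $\langle b,b'\rangle=\sup_{x\in Y}\big(-b(x)-b'(x)\big)$. Then
$$\langle g^{-1}b,g^{-1}b'\rangle=\langle b,b'\rangle+b(go)+b'(go). \tag{6.4}$$
For a geodesic ray $\gamma$ in $Y$, choose $u_\gamma(t)\in\Gamma$ with $u_\gamma(t)o$ within $D$ of $\gamma(t)$.

**Lemma 6.1.**

(a) *We have $\beta_s*\nu\ge c\nu$ for all $s\ge0$. For each $\varepsilon>0$, we have $\beta_s*\nu\le C_\varepsilon\nu+\lambda_s$, where $\lambda_s$ is a positive measure of mass at most $\varepsilon$.*

(b) *The quantity $\langle b_\xi,b_{\xi'}\rangle$ is finite for $\nu\times\nu$-almost every $(\xi,\xi')$.*

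(c) *For almost every $\xi$, every descending ray $\gamma$ of $b_\xi$ satisfies $(u_\gamma(t)|\xi)\ge\alpha t/2$ for all large $t$.*

*Proof.* (a) A descending ray from $o$ provides $u\in B_s$ with $b_\xi(uo)\le-s+2D$. The lower bound follows from (6.3). For the upper bound, integrate Proposition 5.1(a) against $a_\eta(t)\,dt$. Use $a_\eta(t)\le Ce^{\eta s}a_\eta(s+t)$, and let $\eta=\eta_k\to0$.

(b) We have $\langle b_u,b_v\rangle=|u|+|v|-|u^{-1}v|$. If this exceeds $K$ for $(u,v)\in B_s\times B_t$, then $|u^{-1}v|<s+t-K$. By Proposition 5.1(a), the proportion of such pairs tends to zero as $K\to\infty$, uniformly in $s,t$. The condition $\langle b,b'\rangle>K$ is open, so the bound passes to $\nu\times\nu$ by (6.2).

(c) For positive integers $n,K$, let $E_{n,K}$ be the set of $\xi$ for which some $u\in B_n$ has $b_\xi(uo)\le-n+K$ and $(u|\xi)<\alpha n/2$. By (6.3) and (6.1),
$$\nu(E_{n,K})\le e^{-\delta(n-K)}\sum_{u\in B_n}\nu\{\xi':(u|u\xi')<\alpha n/2\}\le C_Ke^{-cn}.$$
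Apply Borel–Cantelli for each $K$. Along any descending ray $\gamma$, we have $|u_\gamma(t)|\le t+C_\gamma$ and $b_\xi(u_\gamma(t)o)\le-t+C_\gamma$. The claim follows. ∎

In particular, $\sup_u(u|\xi)=\infty$ almost everywhere. For such $\xi$, all sequences $u_n$ with $(u_n|\xi)\to\infty$ converge to one point $\operatorname{pr}(\xi)\in\partial X$. The map $\operatorname{pr}$ is Borel and equivariant, and $(u|\xi)=(u|\operatorname{pr}\xi)+O(\kappa)$. Put $\bar\nu=\operatorname{pr}_*\nu$.

Call a ray $\gamma$ *fast towards* $\zeta\in\partial X$ if $\liminf_{t\to\infty}(u_\gamma(t)|\zeta)/t\ge\alpha/2$. Let $\operatorname{Fib}(\zeta)$ be the set of horofunctions all of whose descending rays are fast towards $\zeta$. By Lemma 6.1(c), $b_\xi\in\operatorname{Fib}(\operatorname{pr}\xi)$ almost everywhere.

From now on we assume one of two cases.

- **(W)** $Y$ is a Cayley graph for a finite generating set, and $o=e$.
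- **(N)** $Y$ is the universal cover of a closed negatively curved manifold, as in Theorem B.

**Lemma 6.2.** *There is $M$ such that $|\operatorname{Fib}(\zeta)|\le M$ for all $\zeta$. In case (N) one can take $M=1$.*

*Proof.* Fix integers $L'\ge L+2\kappa$ and $k\ge6(L'+1)/\alpha$. Parametrize by arc length the ray of $T$ from the root towards $\zeta$. For a fast ray $\gamma$, put $u_i=u_\gamma(ik)$. Let $x_i\ge0$ be the position of the projection of $u_i$ to the ray in $T$. Then $\liminf x_i/i\ge\alpha k/2$.

Let $J_\gamma$ be the set of integers $j>x_0$ for which $[j,j+L']$ contains no $x_i$. Its lower density is at least
$$1-\frac{2(L'+1)}{\alpha k}\ge\frac23.$$
For $j\in J_\gamma$, take the first $i$ with $x_{i+1}>j+L'$, and put $u_\gamma[j]=u_i$. Then $[u_i,u_{i+1}]$ contains the part $[j,j+L']$ of the ray in $T$. Also $i\to\infty$ as $j\to\infty$.

If $j\in J_\gamma\cap J_{\gamma'}$, the two corresponding segments have overlap at least $L$. Their increments lie in the finite set $B_{k+2D}$. So Lemma 2.1 gives a constant $R_0$, independent of $\zeta,\gamma,\gamma'$, such that
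$$\big|u_\gamma[j]^{-1}u_{\gamma'}[j]\big|\le R_0. \tag{6.5}$$
For any two fast rays, this occurs for infinitely many $j$.

In case (N), the two rays therefore have the same endpoint at infinity. A normalized horofunction is determined by that endpoint, so $M=1$.

In case (W), consider rays starting at vertices, with $u_\gamma(t)=\gamma(t)$ for integer $t$. By (6.5), the difference of the Busemann functions of two fast rays has oscillation at most $2R_0$.

Among any $N_1=2|B_{R_0}|$ fast rays, infinitely many $j$ belong to more than $|B_{R_0}|$ of the sets $J_\gamma$. For each such $j$, two of the vertices $u_\gamma[j]$ coincide, by (6.5). So two of the rays meet infinitely often, and their Busemann functions differ by a constant. Thus fast rays give fewer than $N_1$ Busemann functions modulo constants.

Let $b\in\operatorname{Fib}(\zeta)$. For a descending ray $\gamma$ of $b$, put
$$b^\gamma(x)=\lim_{t\to\infty}\big(d(x,\gamma(t))+b(\gamma(t))\big).$$
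This is the Busemann function of $\gamma$ plus an integer. We have $b\le b^\gamma$, with equality at $\gamma(0)$. Hence $b=\min_\gamma b^\gamma$ on vertices, and the values on vertices determine $b$.

If $\gamma_0$ descends from $e$, then $b^{\gamma_0}(e)=0$ and $b^\gamma\le b^{\gamma_0}$ at $\gamma(0)$. The oscillation bound gives $0\le b^\gamma(e)\le2R_0$. So all the functions $b^\gamma$ belong to a set that depends only on $\zeta$ and has at most $N_1(2R_0+1)$ elements. Take $M=2^{N_1(2R_0+1)}$. ∎

**Lemma 6.3.** *Let $\Gamma$ act isometrically on a separable metric space $Z$. Every measurable equivariant map $G:(\partial X\times\partial X,\bar\nu\times\bar\nu)\to Z$ is essentially constant.*

*Proof.* Normalize $\bar\nu$ to be a probability measure. Take independent $u\sim\beta_t$ and $\zeta,\zeta',\zeta''\sim\bar\nu$. By (6.1), the visual distance between $u\zeta'$ and $u\zeta''$ tends to zero in probability as $t\to\infty$.

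By Lemma 6.1(a), the laws of $(\zeta,u\zeta')$ are uniformly absolutely continuous with respect to $\bar\nu\times\bar\nu$. By Lusin's theorem, $G$ is uniformly continuous on a compact set of nearly full measure. Therefore
$$d_Z\big(G(u^{-1}\zeta,\zeta'),G(u^{-1}\zeta,\zeta'')\big)=d_Z\big(G(\zeta,u\zeta'),G(\zeta,u\zeta'')\big)\longrightarrow0$$
in probability.

Again by Lemma 6.1(a), the law of $(u^{-1}\zeta,\zeta',\zeta'')$ dominates $c\bar\nu^3$ for every $t$. So $G$ is essentially independent of its second variable. The same argument applies to the first. ∎

## 7. Mean convergence

All Hilbert spaces in this section are complex and separable. Let $\nu_0$ be the image of $\nu$ in $\mathcal L_0$.

In case (N), put $\Gamma_0=\Gamma$. In case (W), let $\Gamma_0$ be the intersection of all subgroups of index at most $2(M^2)!$. This subgroup is normal, and it has finite index because $\Gamma$ is finitely generated.

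Let $(\pi,\mathcal H)$ be a unitary representation and let $\theta\in\mathbb R$. A *$(\pi,\theta)$-field* is a bounded measurable map $F:\mathcal L_0\to\mathcal H$ such that, for every $g$ and $\nu_0$-almost every $b$,
$$\pi(g)F(g^{-1}b)=e^{-i\theta b(go)}F(b). \tag{7.1}$$

**Proposition 7.1.** *Almost every value of a $(\pi,\theta)$-field is fixed by $\Gamma_0$. If a nonzero field exists, then $\theta=0$ in case (N), and $p\theta\in2\pi\mathbb Z$ in case (W). Here $p\ge1$ is an integer independent of $\pi$ and $\theta$.*

*Proof.* We first prove the following claim.

$(*)$ Every measurable equivariant map $G$ from $(\mathcal L_0^2,\nu_0^2)$ to a unitary representation has at most $M^2$ essential values.

Disintegrate $\nu$ over $\bar\nu$, and push the conditional measures to $\mathcal L_0$. The measure over almost every $\zeta$ is carried by $\operatorname{Fib}(\zeta)$. It is therefore purely atomic, with a set $A_\zeta$ of at most $M$ atoms. Quasi-invariance gives $gA_\zeta=A_{g\zeta}$ almost everywhere. So $(\zeta,\zeta')\mapsto G(A_\zeta\times A_{\zeta'})$ is a measurable equivariant map to the separable space of finite subsets, with the Hausdorff metric. It is constant by Lemma 6.3. This proves $(*)$.

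Applied to invariant functions of one variable, $(*)$ shows that $\nu_0$ has at most $M^2$ ergodic components.

Now let $F$ be a nonzero field. By Lemma 6.1(b), (6.4) and (7.1), the map
$$G(b,b')=e^{i\theta\langle b,b'\rangle}F(b)\otimes F(b')$$
is defined almost everywhere and is equivariant for $\pi\otimes\pi$. By $(*)$, a subgroup $\Gamma_1$ of index at most $(M^2)!$ fixes all its essential values. By continuity, $\Gamma_1$ fixes $v\otimes v'$ for all $v,v'$ in the essential range of $F$. Each element of $\Gamma_1$ therefore acts on this range by a single sign $\pm1$. In case (W), it follows that $\Gamma_0$ fixes the range.

Define the cross ratio
$$\operatorname{cr}(b_1,b_2,b_3,b_4)=\langle b_1,b_3\rangle+\langle b_2,b_4\rangle-\langle b_1,b_4\rangle-\langle b_2,b_3\rangle.$$
If $\mathsf S$ interchanges the second and fourth tensor factors, then
$$G(b_1,b_3)\otimes G(b_2,b_4)=e^{i\theta\operatorname{cr}}\ \mathsf S\big(G(b_1,b_4)\otimes G(b_2,b_3)\big).$$
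Let $E=\{F\ne0\}$, which is an invariant set. Then $e^{i\theta\operatorname{cr}}$ has at most $M^8$ essential values on $E^4$.

*Case (N).* Here $M=1$, so $E$ is conull and $e^{i\theta\operatorname{cr}}$ is essentially constant. The measure $\nu_0$ has full support in the sphere at infinity, because $\Gamma$ acts minimally there. The cross ratio is continuous on quadruples of distinct points, so $e^{i\theta\operatorname{cr}}$ is constant on all of them. As $b_1$ moves along an arc towards $b_3$, the cross ratio tends continuously to infinity. Hence $\theta=0$. Applying $(*)$ to $(b,b')\mapsto F(b)$ now shows that $F$ is a constant invariant vector.

*Case (W).* The supremum defining $\langle b,b'\rangle$ may be taken over vertices, so the cross ratio is an integer. We claim that it is essentially unbounded on $E_0^4$ for each ergodic component $E_0$.

Otherwise, fixing typical $b_2,b_4$ gives
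$$\langle b_1,b_3\rangle\le\langle b_1,b_4\rangle+\langle b_2,b_3\rangle+C$$
almost everywhere on $E_0^2$. Then $\langle\cdot,\cdot\rangle$ is essentially bounded on $E_1^2$ for some $E_1\subset E_0$ of positive measure. But for every $n$, the finitely many sets $\{b:b(u)=-n\}$, $u\in S_n$, cover $E_1$ up to a null set. On the square of each of them, $\langle\cdot,\cdot\rangle\ge2n$. This contradiction proves the claim.

For each of the finitely many components, choose $M^8+1$ distinct integers that the cross ratio takes with positive measure on its fourth power. Let $p$ be the product of all positive differences within these lists. The set $E$ contains a component. So $e^{i\theta n}=e^{i\theta n'}$ for two distinct members $n,n'$ of one list, and $p\theta\in2\pi\mathbb Z$. ∎

**Lemma 7.2.** *Let $f\in\mathcal H$, $\phi\in C(\mathcal L_0)$ and $\theta\in\mathbb R$. Every weak limit point of the bounded sequence*
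$$I_k(\phi)=\eta_k\sum_ge^{-(\delta+\eta_k+i\theta)|g|}\,\phi(b_g)\,\pi(g)f$$
*has the form $\int\phi F\,d\nu_0$ for some $(\pi,\theta)$-field $F$.*

*Proof.* Pass to a further subsequence along which $I_k(\psi)$ converges weakly for every $\psi\in C(\mathcal L_0)$. The limit satisfies $\|I(\psi)\|\le\|f\|\int|\psi|\,d\nu_0$. By the Radon–Nikodym theorem for Hilbert spaces, $I=F\nu_0$ with $F$ bounded. As vector-valued measures,
$$\pi(g)\,g_*I_k=e^{-(\delta+\eta_k+i\theta)b(go)}I_k.$$
Passing to the limit and using (6.3) gives (7.1). ∎

We use Fréchet's theorem [Fr]. If the translates $U(s+\cdot)$, $s\ge0$, of a bounded continuous function on $[0,\infty)$ are relatively compact in the supremum norm, then $U(t)=P(t)+o(1)$ for a Bohr almost periodic function $P$.

**Proposition 7.3.**

(a) *Let $\pi$ be finite-dimensional and $\Phi\in C_c(\mathcal L)$. Then $\pi(\mu_t^\Phi)=P(t)+o(1)$, where $P$ is constant in case (N) and $p$-periodic in case (W). If $\pi$ has no nonzero $\Gamma_0$-invariant vector, then $P=0$.*

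(b) *Let $\pi$ be any unitary representation with no nonzero $\Gamma_0$-invariant vector. For all $f\in\mathcal H$ and $\Phi_1,\dots,\Phi_n\in C_c(\mathcal L)$,*
$$\liminf_{t\to\infty}\sum_{i=1}^n\|\pi(\mu_t^{\Phi_i})f\|=0.$$

*Proof.* (a) The matrix function $U(t)=\pi(\mu_t^\Phi)$ is bounded and continuous. By Proposition 5.2, each translate $U(s+\cdot)$ is uniformly within $\varepsilon$ of a function
$$t\mapsto\sum_{i=1}^n A_i\,\pi(\mu_t^{\Phi_i}),\qquad\|A_i\|\le C.$$
These functions form a bounded subset of a finite-dimensional space. So the translates are totally bounded, and Fréchet's theorem gives $U=P+o(1)$.

The Fourier–Bohr coefficient of $P$ at $\theta$ is
$$\widehat P(\theta)=\lim_{\eta\to0}\eta\int_0^\infty e^{-(\eta+i\theta)t}U(t)\,dt.$$
Substitute $x=|g|-t$ in the term indexed by $g$. This gives $\widehat P(\theta)f=\lim_kI_k(\phi)$, where
$$\phi(b)=\int_{\mathbb R}e^{(\delta+i\theta)x}\,\Phi(b+x)\,dx.$$
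Indeed, the restriction $t\ge0$ affects only finitely many $g$, and $e^{\eta x}\to1$ uniformly on the relevant compact interval.

By Lemma 7.2 and Proposition 7.1, the range of $\widehat P(\theta)$ is fixed by $\Gamma_0$. Moreover $\widehat P(\theta)=0$ unless $\theta=0$ in case (N), or $p\theta\in2\pi\mathbb Z$ in case (W). An almost periodic function is determined by its coefficients, so (a) follows.

(b) Write $\mathcal H=\mathcal H_1\oplus\mathcal H_2$, where $\mathcal H_1$ is the closed span of the finite-dimensional subrepresentations. By (a) and (5.4), the operators tend strongly to zero on $\mathcal H_1$. So assume $f\in\mathcal H_2$.

The representation $\mathcal H_2\otimes\overline{\mathcal H_2}$ has no nonzero $\Gamma_0$-invariant vector. Such a vector would be a Hilbert–Schmidt operator commuting with $\Gamma_0$. It would give a nonzero finite-dimensional $\Gamma_0$-invariant subspace of $\mathcal H_2$, whose finitely many translates would span a finite-dimensional subrepresentation.

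Put $\psi(g)=|\langle\pi(g)f,f\rangle_{\mathcal H}|^2$. Apply Lemma 7.2 and Proposition 7.1 to $f\otimes\bar f$, with $\theta=0$ and $\phi=1$. We get $\nu_{\eta_k}(\psi)\to0$. By (6.2), $\liminf_{t\to\infty}\beta_t(\psi)=0$.

Choose $r$ so that (5.4) holds for all $\Phi_i$. For every $\varepsilon>0$, Proposition 5.1(a) gives
$$\|\pi(\mu_t^{\Phi_i})f\|^2\le C(\beta_{t+r}*\beta_{t+r})\big(\sqrt\psi\,\big)\le CC_\varepsilon\,\beta_{2t+2r}(\psi)^{1/2}+C\varepsilon\|f\|^2.$$
This proves (b). ∎

## 8. Pointwise convergence

Fix a p.m.p. action, and write $\mathbb E_0f=\mathbb E[f|\Gamma_0]$.

**Proposition 8.1.** *For $f\in L\log L$ and $\Phi\in C_c(\mathcal L)$, we have $\pi(\mu_t^\Phi)(f-\mathbb E_0f)\to0$ almost everywhere.*

*Proof.* First let $f$ be bounded. Subtracting $\mathbb E_0f$, we may assume $\mathbb E_0f=0$. Take $\varepsilon>0$ and the functions $\Phi_i$ from Proposition 5.2. For fixed $t$, almost everywhere and for all $s\ge0$,
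$$|\pi(\mu^\Phi_{s+t})f|\le\varepsilon\|f\|_\infty+C\sum_i\mathcal M\big(\pi(\mu_t^{\Phi_i})f\big).$$
The right side does not depend on $s$. By Theorem C,
$$\Big\|\limsup_{s\to\infty}|\pi(\mu_s^\Phi)f|\Big\|_2\le\varepsilon\|f\|_\infty+C\sum_i\|\pi(\mu_t^{\Phi_i})f\|_2.$$
Since $\Gamma_0$ is normal, the cyclic representation generated by $f$ has no nonzero $\Gamma_0$-invariant vector. By Proposition 7.3(b), a suitable $t$ makes the last sum arbitrarily small. Let $\varepsilon\to0$.

For general $f$, put $f_n=f\mathbf 1_{\{|f|>n\}}$. By the bounded case and (5.4),
$$\limsup_{t\to\infty}|\pi(\mu_t^\Phi)(f-\mathbb E_0f)|\le C\mathcal Mf_n+C\sum_{g\Gamma_0\in\Gamma/\Gamma_0}|\pi(g)\mathbb E_0f_n|.$$
The finite sum tends to zero in $L^1$. Applying Theorem C to $af_n$ gives $\limsup_n\|\mathcal Mf_n\|_1\le C/a$ for every $a>0$. So the first term also tends to zero in $L^1$. ∎

**Proof of Theorem A.** In case (W), take $\Phi(b)=\max(0,1-|b(o)|)$. Then $\mu_n^\Phi=e^{-\delta n}\mathbf 1_{S_n}$.

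Apply Proposition 7.3(a) to the regular representation of $\Gamma/\Gamma_0$. For every coset, $e^{-\delta n}|S_n\cap g\Gamma_0|$ converges along each residue class modulo $p$. Submultiplicativity of $|S_n|$ gives $|S_n|\ge e^{\delta n}$. This proves the asymptotic formula for $|S_n|$. It also shows that the image of $\sigma_{pn+r}$ in $\Gamma/\Gamma_0$ converges to a probability measure $\rho_r$.

The function $\pi(\sigma_n)\mathbb E_0f$ depends only on this image. By Proposition 8.1, $\pi(\sigma_n)(f-\mathbb E_0f)\to0$ almost everywhere. This proves pointwise convergence for spheres.

For balls, write
$$\beta_n=\sum_{j=0}^n\frac{|S_{n-j}|}{|B_n|}\,\sigma_{n-j}.$$
The coefficients are at most $Ce^{-\delta j}$ and converge along residue classes. All the averages are dominated by $C\mathcal Mf$. This gives pointwise convergence for balls and, by Theorem C, all the assertions about norm convergence.

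If $\Gamma_0$ acts ergodically, as it does in a weakly mixing action, every limit equals $\int f\,dm$. ∎

**Proof of Theorem B.** The group $\Gamma$ is non-elementary hyperbolic, so case (N) applies. Fix $x\in Y$. For $\psi\in C_c(\mathbb R)$, take $\Phi(b)=\psi(b(x))$. Propositions 7.3(a) and 8.1 give
$$e^{-\delta t}\sum_g\psi\big(d(x,go)-t\big)\,\pi(g)f\ \longrightarrow\ \lambda(\psi)\,\mathbb E[f|\Gamma]$$
almost everywhere, where $\lambda(\psi)$ is the limit for $f=1$.

The positive functional $\lambda$ satisfies $\lambda(\psi(\cdot-a))=e^{\delta a}\lambda(\psi)$. It is therefore a multiple of $e^{\delta s}\,ds$, and has no atoms. For $f\ge0$, we can thus approximate the indicator of $[-K,0]$ from above and below by continuous functions. The terms with $d(x,go)<t-K$ contribute at most $Ce^{-\delta K}\mathcal Mf$. Letting $K\to\infty$, we obtain
$$e^{-\delta t}\sum_{d(x,go)\le t}\pi(g)f\ \longrightarrow\ c(x,o)\,\mathbb E[f|\Gamma] \tag{8.1}$$
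almost everywhere, where $c(x,o)=\lim_te^{-\delta t}\#\{g:d(x,go)\le t\}>0$. Taking $x=o$ and using domination by $\mathcal Mf$ proves part 1.

For part 2, let $\mathcal D\subset Y$ be a bounded measurable fundamental domain. Since $f(gy,\omega)=f(y,g^{-1}\omega)$,
$$e^{-\delta t}\int_{B(x,t)}f(y,\omega)\,dy=\int_{\mathcal D}e^{-\delta t}\sum_{d(x,gy)\le t}f(y,g^{-1}\omega)\,dy.$$
The integrand is dominated by $C\mathcal M(f(y,\cdot))(\omega)$, which is integrable on $\mathcal D\times\Omega$ by Theorem C. Apply (8.1) with base point $y$. By Fubini's theorem and dominated convergence, for almost every $\omega$ the limit is
$$\int_{\mathcal D}c(x,y)\int_\Omega f(y,\cdot)\,dm\,dy.$$
By Roblin's form of Margulis's counting theorem [Ro, Théorème 4.1.1], $c(x,y)$ is a constant multiple of $h_0(x)h_0(y)$. Dividing by the same formula for $f=1$ proves part 2. ∎
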